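\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\numberwithin{equation}{section}

\begin{document}
\title[Prime solutions with linear rank]{Diophantine equations in the primes with rank linear in the number of equations}
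\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\p$ be a system of $r$ integral polynomials of degree $d\geq2$. We prove the Hardy--Littlewood formula for the prime solutions of $\p(\x)=\s$ when every nontrivial \emph{rational} combination of the leading forms has Birch rank at least $288\,d^22^d\log(3d)\,r$. In particular Schmidt rank $C(d)r$ suffices, and the order in $r$ is best possible. It also suffices that every $m$-dimensional space of rational combinations contain one form of rank at least $C(d)\,m\log^4(2r)$, so individual forms may have rank polylogarithmic in $r$.
\end{abstract}

\maketitle

\section{Background and main results}

Throughout, $\p=(\p_1,\dots,\p_r)$ is a system of integral polynomials of degree $d\geq2$ in $\x=(x_1,\dots,x_n)$, the system of their degree $d$ parts is $\f$, and $D=dr$. For $\s\in\Z^r$ the prime solutions of $\p(\x)=\s$ are counted by
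\[
\mathcal M_{\p,\s}(N)=\sum_{\x\in[N]^n,\ \p(\x)=\s}\Lambda(x_1)\cdots\Lambda(x_n).
\]
The circle method predicts that this is close to $N^{n-D}$ times the product of the local densities
\begin{align*}
\mu_p(\s)&=\lim_{t\to\infty}\frac{p^{tr}M(p^t)}{\phi(p^t)^n},\\
\mu_\infty(N,\s)&=\int_{\R^r}\int_{[0,1]^n}e\big(\tau\cdot(\f(\xi)-N^{-d}\s)\big)\,d\xi\,d\tau,
\end{align*}
where $M(p^t)$ counts the solutions modulo $p^t$ whose coordinates are units.

Let $\B_d(\f)$ be the codimension of the set on which the Jacobian of $\f$ has rank less than $r$. Cook and Magyar \cite{CM} confirmed the prediction, with error $O(N^{n-D}/\log N)$, when $\B_d(\f)\geq\chi(r,d)$. Their $\chi(r,2)$ is doubly exponential in $r^2$, and their $\chi(1,d)$ is of tower type. Yamagishi \cite{Ya} obtained an exponential bound for one form. Liu and Zhao \cite{LZ} treated smooth complete intersections with $n\geq4^{d+2}d^2r^5$, and Liu and Xie \cite{LX1,LX2} took up unequal degrees. For one nonsingular form Diao and Yamagishi \cite{DY} need $n\geq24d^42^d$, and for one quadratic form very few variables are enough \cite{Zh,Gr}.

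The dependence on $r$ is a problem already for integer points. Birch \cite{Bi} requires $\B_d(\f)>r(r+1)(d-1)2^{d-1}$. Schmidt \cite{Sch} requires $h_\Q(\f)\geq C(d)r^2$, where the \emph{Schmidt rank} $h_\Q(\f)$ is the least $h$ such that some nontrivial rational combination of the $\f_i$ is a sum of $h$ products of rational forms of lower degree. Dietmann \cite{Di} and Schindler \cite{Sc} showed that in Birch's theorem, too, only rational combinations matter. Bounds linear in $r$ were found by Rydin Myerson for smooth intersections of quadrics \cite{RM1} and for generic systems \cite{RM2}, and Kim and Yeon \cite{KY} have reached $n\geq4r+1$ for quadrics. In these linear results every \emph{real} combination of the forms has large rank, which is much more restrictive. For example, a nonsingular form in $k$ variables over a totally real field of degree $r$ gives $r$ rational forms whose nontrivial rational combinations have rank $kr$, while some real combinations have rank $k$.

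Cook and Magyar asked whether large Schmidt rank is enough for the primes. After partial progress by Xiao and Yamagishi \cite{XY}, this was answered by Baily and Lampert \cite{BL}, whose comparison of $h_\Q(\f)$ with $\B_d(\f)$ costs a further factor of $r$. Our aim is to obtain the right order in $r$ under hypotheses involving only rational combinations.

\begin{defin}
The Birch rank $\B(F)$ of a single form $F$ is the codimension of $\{\x\in\C^n:\nabla F(\x)=0\}$. For $1\leq m\leq r$ set
\[
\B^{(m)}(\f)=\min_{W}\ \max_{b\in W}\ \B(b\cdot\f),
\]
where $W$ runs over the $m$-dimensional subspaces of $\Q^r$.
\end{defin}

Thus $\B^{(1)}(\f)$ is the least rank of a nontrivial rational combination, the invariant of Dietmann and Schindler. Put
\[
c_d=288\,d^22^d\log(3d),\qquad L=1+\lfloor\log_2r\rfloor .
\]

\begin{thm}\label{T1}
Suppose that $\B^{(1)}(\f)\geq c_d\,r$. Then $\prod_p\mu_p(\s)$ and $\mu_\infty(N,\s)$ converge and are bounded uniformly in $N$ and $\s$, and for every $A>0$
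\begin{equation}\label{asy}
\mathcal M_{\p,\s}(N)=\prod_p\mu_p(\s)\,\mu_\infty(N,\s)\,N^{n-D}+O\big(N^{n-D}(\log N)^{-A}\big)
\end{equation}
uniformly in $\s$. The product is positive if $\p(\x)=\s$ has a nonsingular solution in $p$-adic units for every $p$.

If there is a $\Theta<1$ such that no Dirichlet $L$-function vanishes in $\operatorname{Re}z>\Theta$, then the error term is $O(N^{n-D-\delta})$ for some $\delta>0$.
\end{thm}

Such a half-plane, with $\Theta=7/8$, is the main result of the preprint \cite{OAI}. Only the last sentence of the theorem uses it.

At the price of a power of $\log r$, a rank of order $r$ is needed only for subspaces whose dimension is of order $r$.

\begin{thm}\label{T2}
The conclusions of Theorem \ref{T1} also hold if
\[
\B^{(m)}(\f)\geq5c_dL^4\,m\qquad(1\leq m\leq r).
\]
\end{thm}

This is an analogue, for arbitrary forms, of the usual condition that the coefficient matrix of a diagonal system contain many disjoint nonsingular $r\times r$ blocks; see \cite{LPW}.

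\begin{cor}\label{C1}
The conclusions of Theorem \ref{T1} hold in each of the following cases.
\begin{enumerate}
\item $\B_d(\f)\geq c_dr$. Thus one may take $\chi(r,d)=c_dr$ in \cite{CM}.
\item $\f=0$ is a smooth complete intersection and $n\geq(c_d+1)r$.
\item $h_\Q(\f)\geq d^24^dc_d\,r$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $b\in\Q^r$ be nonzero. The Jacobian of $\f$ drops rank on the singular locus of $b\cdot\f$, which gives (1). In case (2), $b\cdot\f$ vanishes on this locus by Euler's identity, so $r-1$ of the forms $\f_i$ cut the locus down to the origin. Hence $\B(b\cdot\f)\geq n-r+1$. For (3) use the theorem of Baily and Lampert \cite[Theorem 1.4]{BL} that every rational form $F$ of degree $d$ satisfies $h_\Q(F)\leq(2^{d-1}-1)(d-1)^2\binom{d}{\lfloor d/2\rfloor}\B(F)$.
\end{proof}

The bound in (2) is smaller than $4^{d+2}d^2r^5$ whenever $r\geq2$. For $r=1$ it is smaller than $24d^42^d$ when $d\geq6$.

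The order in $r$ in Theorem \ref{T1} and Corollary \ref{C1}(3) is optimal, and Theorem \ref{T2} is optimal up to the factor $O_d(L^4)$. To see this, fix $m\leq r$ and take
\[
\p_i=\sum_{j=1}^{dm-1}j^{\,i-1}x_j^d\qquad(1\leq i\leq m).
\]
Let the other $r-m$ forms have the same shape in a large number of new variables. Then $\B^{(j)}(\f)\geq(d-1)m$ for $j\leq m$, and $\B^{(j)}(\f)$ is as large as we please for $j>m$. Also $h_\Q(\f)\geq\frac12\B^{(1)}(\f)$, as for any system. But $\p$ takes only $O(N^{D-1})$ values on $[N]^n$, so $\mathcal M_{\p,\s}(N)\gtrsim N^{n-D+1}$ for some $\s$.

\section{Overview}

For arbitrary functions $w_1,\dots,w_n$ on $[N]$ bounded by $1$, set
\begin{equation}\label{S}
S(\alpha)=\E_{\x\in[N]^n}\,w_1(x_1)\cdots w_n(x_n)\,e(\alpha\cdot\p(\x)).
\end{equation}
We show that $|S|\geq\eps$ on a set of measure $O(\eps^{-11/12}N^{-D})$, up to logarithms. Since the exponent is less than $1$, a logarithmic saving on the minor arcs then finishes the proof, and one monomial is enough to provide such a saving.

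Consider first the case $w_i=1$. Let $\Gamma$ be the system of multilinear forms attached to $\f$. If $S(\alpha)$ and $S(\alpha+\gamma)$ are both large, Weyl differencing produces many short integer points $\h$ at which the gradient of $\gamma\cdot\Gamma$ is nearly integral. When $\gamma$ is small the gradient must be nearly zero. This is the starting point of Rydin Myerson's repulsion argument \cite{RM1}, which concludes that $\gamma$ is tiny. Under our hypotheses that conclusion is not available, because $\gamma$ may point in an irrational direction of low rank.

Instead we bound the volume of the set of such $\gamma$. Suppose $\h$ is a critical point of $\gamma\cdot\Gamma$ that moves smoothly with $\gamma$. Then $\gamma\cdot\Gamma(\h)=0$, and differentiating gives $d\gamma\cdot\Gamma(\h)=0$. So $r$ critical points with independent values $\Gamma(\h)$ leave $\gamma$ no freedom. This is Sard's argument, and we use a quantitative form of it in the spirit of Yomdin \cite{Yo}. Since our points are integral, a linear relation among the vectors $\Gamma(\h)$ is \emph{rational}, and in the absence of one their determinant is at least $1$ in size. This is why only rational combinations occur.

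To admit weights we split the variables into blocks, as in \cite{CM}, and apply the Cauchy--Schwarz inequality to one block after another, as Liu and Zhao do in \cite{LZ}. We use three blocks, each of which must keep a fixed share of the rank of all rational combinations at once. A random partition has this property. The proof combines B\'ezout's theorem with a sampling argument of the kind used by Clarkson and Shor \cite{CS}.

\subsection{Outline and notation}
Section 3 contains the volume bound and Section 4 the partition. Section 5 proves the estimate for $S$ and treats the minor arcs. Sections 6 and 7 deal with the major arcs and the singular series and complete the proofs. Section 8 describes what remains open.

We write $[N]=\{1,\dots,N\}$, $e(x)=e^{2\pi ix}$, $\T=\R/\Z$, and $\E$ for an average. For a vector, $|\cdot|$ is the supremum norm and $\|\cdot\|$ is the distance in that norm to the integer lattice. For a set, $|\cdot|$ is its cardinality or its measure. The integer $N$ is large. The notation $X\lesssim Y$ means $X=O(Y)$. Implied constants may depend on the fixed systems of polynomials and on parameters such as $A$ and $K$, but never on $N$, $\s$ or the weights.

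\section{A counting lemma}

For a real form $F$ of degree $d$ in $n$ variables, possibly zero, let $\widetilde F(h_1,\dots,h_d)$ be the symmetric multilinear form with $\widetilde F(\x,\dots,\x)=d!\,F(\x)$. Write $\h=(h_1,\dots,h_d)$ and $\h'=(h_1,\dots,h_{d-1})$, regard $\widetilde F(\h',\cdot)$ as a vector in $\R^n$, and set
\[
\nu(F)=N^{-(d-1)n}\,\big|\{\h'\in\Z^{(d-1)n}:\ |\h'|\leq N,\ \|\widetilde F(\h',\cdot)\|\leq1/N\}\big|.
\]
In this section $\g$ is a fixed system of $r$ integral forms of degree $d$, and we put $\Gamma=(\widetilde\g_1,\dots,\widetilde\g_r)$ and $\Gamma_\gamma=\gamma\cdot\Gamma$. Note that $\nu(\gamma\cdot\g)$ depends only on $\gamma$ modulo $1$. Our goal is the following.

\begin{prop}\label{count}
Let $K\geq1$ and $0<\kappa\leq1$. Let $E\subseteq\T^r$ be a measurable set such that $\nu((\alpha-\alpha')\cdot\g)\geq\kappa$ for all $\alpha,\alpha'\in E$.
\begin{enumerate}
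\item[(a)] If $\B^{(1)}(\g)\geq Kr$, then $|E|\lesssim\kappa^{-2d^2/K}N^{-D}$.
\item[(b)] If $\B^{(m)}(\g)\geq Km$ for all $m$, then $|E|\lesssim\kappa^{-5d^2L^2/K}N^{-D}$.
\end{enumerate}
\end{prop}

We begin with an integer version of the positive correlation of multilinear varieties over finite fields; compare \cite{Lo}.

\begin{lemma}\label{bohr}
Let $\lambda_1,\dots,\lambda_J$ be real functions of $h=(h_1,\dots,h_k)\in(\Z^n)^k$. Suppose that $\lambda_j$ depends only on the $h_i$ with $i$ in a nonempty set $P_j$, and is affine-linear in each of them. Let $\lambda_j^*$ be the sum of the terms of $\lambda_j$ that involve every $h_i$ with $i\in P_j$. Then for $T,\eta>0$
\[
\big|\{|h|\leq2T:\ \|\lambda_j(h)\|\leq2\eta\ \ \forall j\}\big|\lesssim\big|\{|h|\leq T:\ \|\lambda_j^*(h)\|\leq\eta\ \ \forall j\}\big|.
\]
If $T\geq1$ and $Y,Y'$ are two sets of the shape on the right, with the same $T$ and $\eta$, then $|Y\cap Y'|\gtrsim T^{-kn}|Y||Y'|$. The constants depend only on $k$, $n$ and the number of functions.
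\end{lemma}

\begin{proof}
A positive proportion of the set on the left lies in a cube of side $T$ and is mapped by each $\lambda_j$ into an arc of $\T$ of length $2^{-k}\eta$. Modify this subset for $i=1,\dots,k$ in turn. In each nonempty fibre obtained by fixing all variables but $h_i$, choose a point $h_i^0$, and replace each $h_i$ in the fibre by $h_i-h_i^0$. This preserves the cardinality and makes $|h_i|\leq T$. A function with $i\notin P_j$ is unaffected. A function with $i\in P_j$ is replaced by its part linear in $h_i$. The new values are differences of two old ones, so they lie in an arc centred at $0$ of twice the length. After $k$ steps we have a subset of the set on the right.

For the second statement, some $a$ with $|a|\leq2T$ has $|Y\cap(Y'+a)|\gtrsim T^{-kn}|Y||Y'|$. Apply the first statement to this intersection.
\end{proof}

In particular
\begin{equation}\label{sub}
\nu(F\pm F')\gtrsim\nu(F)\,\nu(F').
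\end{equation}
We also need Weyl's inequality and Davenport's shrinking lemma, in the following forms. They are contained in \cite[Lemmas 2.1--2.4]{Bi}; see \cite[Section 3]{LZ} for the versions with logarithms and lower order terms.

\begin{lemma}\label{weyl}
If $P$ is a real polynomial of degree at most $d$ whose degree $d$ part is $F$, then
\begin{equation}\label{W1}
|\E_{\x\in[N]^n}e(P(\x))|^{2^{d-1}}\lesssim(\log N)^n\,\nu(F).
\end{equation}
For $1\leq T\leq N$ one has
\begin{equation}\label{W2}
\big|\{|\h'|\leq T:\ \|\widetilde F(\h',\cdot)\|\leq T^{d-1}N^{-d}\}\big|\gtrsim\nu(F)\,T^{(d-1)n}.
\end{equation}
The constants depend only on $n$ and $d$.
\end{lemma}

Let $\nabla\Gamma_\gamma$ denote the gradient in all $dn$ variables, and define the set of approximate critical points
\[
\Sigma_T(\gamma)=\{\h\in\Z^{dn}:\ |\h|\leq T,\ \|\nabla\Gamma_\gamma(\h)\|\leq T^{d-1}N^{-d}\}.
\]

\begin{lemma}\label{span}
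Suppose that $\B^{(m)}(\g)\geq k\geq1$. There is a constant $C_0\geq1$ with the following property. If $\nu(\gamma\cdot\g)\geq\kappa$, where $0<\kappa\leq1$, and $T$ is an integer with $C_0\kappa^{-d/k}\leq T\leq N$, then the vectors $\Gamma(\h)$ with $\h\in\Sigma_T(\gamma)$ span a space of dimension at least $r-m+1$.
\end{lemma}

\begin{proof}
Put $\Sigma=\Sigma_T(\gamma)$ and $\eta=T^{d-1}N^{-d}$. The set $\Sigma$ is the intersection of $d$ sets, one for the gradient in each $h_i$. Each has $\gtrsim\kappa T^{dn}$ elements, by \eqref{W2} and symmetry. Lemma \ref{bohr} gives
\begin{equation}\label{lower}
|\Sigma|\gtrsim\kappa^dT^{dn}.
\end{equation}
Suppose that the conclusion fails. Then the space $W$ of those $b\in\Q^r$ for which $\Gamma_b$ vanishes on $\Sigma$ has dimension at least $m$. We first find $b\in W\cap\Z^r$ and a prime $T/2<p<T$ such that
\begin{equation}\label{modp}
\big|\{|\h'|\leq T:\ \Gamma_b(\h',\cdot)\equiv0\bmod p\}\big|\lesssim T^{(d-1)n-k}.
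\end{equation}

Let $X_b$ be the cone $\Gamma_b(\h',\cdot)=0$. The dimension in a family of cones over $\mathbb A^r_\Z$ is upper semicontinuous. So there are finitely many polynomials $R_i\in\Z[b]$, depending only on $\g$ and $k$, such that over any field $\codim X_b\geq k$ if and only if some $R_i(b)\neq0$. Over $\C$ the cone $X_b$ meets the diagonal $h_1=\dots=h_{d-1}$ in the singular locus of $b\cdot\g$, and hence $\codim X_b\geq\B(b\cdot\g)$. Therefore some $R_i$ is not identically zero on $W$.

By Cramer's rule $W$ has an integral basis of size $T^{O(1)}$, and $R_i$ is nonzero at some bounded integral combination $b$ of this basis. The integer $R_i(b)$ has size $T^{O(1)}$, so it has $O(1)$ prime factors exceeding $T/2$. If $C_0$ is large, there is a prime $T/2<p<T$ that does not divide it. Then $X_b$ has codimension at least $k$ over $\mathbb F_p$, and bounded degree, so it has $O(p^{(d-1)n-k})$ points over $\mathbb F_p$. This proves \eqref{modp}.

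Now let
\[
\omega(\h)=\prod_{i,j}\Big(1-\frac{|h_{ij}|}{T}\Big)_+,\qquad\varpi(\xi)=\prod_{l=1}^{dn}\Big(1-\frac{\|\xi_l\|}{\eta}\Big)_+ .
\]
By Lemma \ref{bohr} with parameters $T/2$ and $\eta/2$, and because $\Gamma_b=0$ on $\Sigma$,
\[
|\Sigma|\lesssim\sum_\h\omega(\h)\,\varpi(\nabla\Gamma_\gamma(\h))=\sum_\h\omega(\h)\,\varpi(\nabla\Gamma_\gamma(\h))\,e(\Gamma_b(\h)/p).
\]
The Fourier coefficients of $\varpi$ are nonnegative and sum to $1$. So for some $u\in\Z^{dn}$
\[
|\Sigma|\lesssim\Big|\sum_\h\omega(\h)\,e\big(\Gamma_b(\h)/p+u\cdot\nabla\Gamma_\gamma(\h)\big)\Big|.
\]
The phase is affine-linear in $h_d$. Let $\lambda_j(\h')$ be the coefficient of $h_{dj}$. Every term of $u\cdot\nabla\Gamma_\gamma$ omits one of $h_1,\dots,h_d$, so with $P_j=[d-1]$ the function $\lambda_j^*$ is the $j$th coordinate of $\Gamma_b(\h',\cdot)/p$. Summing over $h_d$ gives
\[
|\Sigma|\lesssim T^n\sum_{|\h'|\leq T}\prod_{j=1}^n\big(1+T\|\lambda_j(\h')\|\big)^{-2}.
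\]
Sort the $\h'$ according to a vector $z\in\Z^n$ with $|z|\leq T/2$ and $\|\lambda_j(\h')-z_j/T\|\leq1/T$ for all $j$. By Lemma \ref{bohr}, each class has size at most a constant times the number of $|\h'|\leq T$ with $\|\Gamma_b(\h',\cdot)/p\|\leq1/T$. Since $p<T$, these are the points counted in \eqref{modp}. As $\sum_z\prod_j(1+|z_j|)^{-2}$ converges, we obtain $|\Sigma|\lesssim T^{dn-k}$. This contradicts \eqref{lower} if $C_0$ is large.
\end{proof}

The next lemma is the form of Sard's theorem that we need. It makes no assumption on rank.

\begin{lemma}\label{sard}
Let $1\leq t\leq r$, let $\rho,\eta>0$, and let $T_1,\dots,T_t\geq1$. Let $Z$ be the set of $\gamma\in\R^r$ with $|\gamma|\leq\rho$ for which there are $\h^{(1)},\dots,\h^{(t)}\in\R^{dn}$ such that
\[
|\h^{(i)}|\leq T_i,\qquad|\nabla\Gamma_\gamma(\h^{(i)})|\leq\eta\,T_i^{d-1},
\]
and the matrix with rows $\Gamma(\h^{(i)})$ has a $t\times t$ minor of absolute value at least $1$. Then
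\[
|Z|\lesssim\rho^{r-t}\eta^t(T_1\cdots T_t)^d,
\]
uniformly in $\rho$, $\eta$ and the $T_i$.
\end{lemma}

\begin{proof}
We may assume that the minor is formed from the first $t$ columns. We use three standard facts about semialgebraic sets \cite[Chapters 3, 6 and 7]{vdD}:
\begin{itemize}
\item a semialgebraic surjection has a semialgebraic section;
\item a semialgebraic function on a subset of $\R^r$ is $C^1$ on an open subset of full measure;
\item in a semialgebraic family of sets, the number of isolated points of a member is bounded.
\end{itemize}
By the first, the $\h^{(i)}$ may be chosen as fixed semialgebraic functions of $(\gamma,\rho,\eta,T_1,\dots,T_t)$. Fix the parameters, and by the second fact discard a null set of $\gamma$ so that these functions are $C^1$ in $\gamma$.

Let $\mathcal F_i$ be the following set of $dn+1$ functions of $\gamma$: the function $\varphi_i=\gamma\cdot\Gamma(\h^{(i)})$, and the coordinates of $\eta T_i^{d-1}\h^{(i)}$. All of them are $O(\eta T_i^d)$; for $\varphi_i$ this follows from Euler's identity. By the chain rule,
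\[
\Gamma(\h^{(i)})=\operatorname{grad}_\gamma\varphi_i-\sum_{l=1}^{dn}(\partial_l\Gamma_\gamma)(\h^{(i)})\,\operatorname{grad}_\gamma\h^{(i)}_l .
\]
So at each point $\Gamma(\h^{(i)})$ is a combination, with coefficients bounded by $1$, of the gradients of the members of $\mathcal F_i$. Expanding the minor row by row gives
\[
1\leq\sum_G|\det G'(\gamma)|,
\]
where $G$ runs over the maps $(G_1,\dots,G_t,\gamma_{t+1},\dots,\gamma_r)$ with $G_i\in\mathcal F_i$.

Each $G$ takes its values in a box of volume $O(\rho^{r-t}\prod_i\eta T_i^d)$. A point with $\det G'\neq0$ is isolated in its fibre, so by the third fact each value is taken at $O(1)$ such points, uniformly in the parameters. Integrating over $Z$ and changing variables proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Put $X=\kappa^{-d/K}$. Fix $0<c<1/4$ so small that $|\gamma|\leq cT^{1-d}$ and $|\h|\leq T$ imply $|\nabla\Gamma_\gamma(\h)|\leq1/2$. Then
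\begin{equation}\label{real}
|\gamma|\leq cT^{1-d},\ \ \h\in\Sigma_T(\gamma)\quad\Longrightarrow\quad|\nabla\Gamma_\gamma(\h)|\leq N^{-d}T^{d-1}.
\end{equation}

(a) Let $T=\lceil C_0X^{1/r}\rceil$. If $T>N$, then $X^d\gtrsim N^D$ and there is nothing to prove. Otherwise cover $\T^r$ by $O(T^{(d-1)r})$ cubes of side $cT^{1-d}$. In a cube that meets $E$, fix $\alpha_0\in E$ and consider the differences $\gamma=\alpha-\alpha_0$ with $\alpha\in E$ in the same cube. Lemma \ref{span}, with $m=1$, gives $r$ points of $\Sigma_T(\gamma)$ at which the values of $\Gamma$ are independent. Their determinant is a nonzero integer. By \eqref{real} and Lemma \ref{sard}, the part of $E$ in this cube has measure $O(N^{-D}T^{dr})$. Hence
\[
|E|\lesssim T^{(2d-1)r}N^{-D}\lesssim X^{2d}N^{-D}.
\]

(b) We run the same argument on $L$ scales. For $0\leq j<L$ let
\[
H_j=\lceil C_0X^{1/2^j}\rceil,\qquad\rho_j=cH_j^{1-d},\qquad t_j=r-2^j+1.
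\]
Then $H_j^{2^j}\lesssim X$, and $\rho_j$ is nondecreasing in $j$. If $H_{L-1}>N$, then $X^{2d}\gtrsim N^D$ and we are done. Otherwise let $j_0$ be the least $j$ with $H_j\leq N$.

Let $j\geq j_0$, and let $\mathcal Q$ be a cube of side $\rho_j$. Fix $\alpha_0\in E\cap\mathcal Q$, and let $\gamma=\alpha-\alpha_0$ with $\alpha\in E\cap\mathcal Q$. By Lemma \ref{span} with $m=2^i$, the set $\Gamma(\Sigma_{H_i}(\gamma))$ spans a space of dimension at least $t_i$ for each $i\geq j$. We can therefore choose $t_j$ points with independent values of $\Gamma$ as follows. First take $t_{L-1}\leq2^{L-1}$ of them from $\Sigma_{H_{L-1}}(\gamma)$. Then take $t_i-t_{i+1}=2^i$ of them from $\Sigma_{H_i}(\gamma)$, for $i=L-2,\dots,j$. The product of the corresponding bounds $H_i$ is $O(X^L)$.

The implication \eqref{real} applies to each of these points. Moving $\gamma$ by at most $\eta$ changes the gradient at a point of size $H_i$ by $O(\eta H_i^{d-1})$. So for $N^{-d}\leq\eta\leq\rho_j$, Lemma \ref{sard} shows that the $\eta$-neighbourhood of $E\cap\mathcal Q$ has measure
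\begin{equation}\label{nbhd}
\lesssim\eta^{\,r-2^j+1}X^{dL}.
\end{equation}

If $j>j_0$, take $\eta=\rho_{j-1}$ in \eqref{nbhd}. It follows that $E\cap\mathcal Q$ is covered by
\[
\lesssim\rho_{j-1}^{-2^j}X^{dL}\lesssim X^{d(L+2)}
\]
cubes of side $\rho_{j-1}$. If $j=j_0$, take $\eta=N^{-d}$. Either $j_0=0$, or $N^{2^{j_0}}<H_{j_0-1}^{2^{j_0}}\lesssim X^2$. In both cases $|E\cap\mathcal Q|\lesssim X^{d(L+2)}N^{-D}$. Finally, $\T^r$ is covered by $O(X^{2d})$ cubes of side $\rho_{L-1}$, because $r<2^L$. Multiplying these bounds gives
\[
|E|\lesssim X^{2d+dL(L+2)}N^{-D}\leq X^{5dL^2}N^{-D}.\qedhere
\]
\end{proof}

\section{A decomposition of forms}

For $I\subseteq[n]$, let $\f^I$ be the part of $\f$ made up of the monomials that contain at least one $x_i$ with $i\in I$. Put $\ell=\log(3d)$.

\begin{prop}\label{decomp}
Let $K\geq100$.
\begin{enumerate}
\item[(a)] If $\B^{(1)}(\f)\geq6\ell Kr$, there is a partition $[n]=I_1\cup I_2\cup I_3$ with $\B^{(1)}(\f^{I_a})\geq Kr$ for $a=1,2,3$.
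\item[(b)] If $\B^{(m)}(\f)\geq12\ell L^2Km$ for all $m$, there is such a partition with $\B^{(m)}(\f^{I_a})\geq Km$ for all $m$ and $a$.
\end{enumerate}
\end{prop}

For a form $F$ and a subspace $W\subseteq\Q^r$ define
\[
\B_I(F)=\codim\{\x\in\C^n:\partial_iF(\x)=0\text{ for }i\in I\},\qquad\B_I(W)=\max_{b\in W}\B_I(b\cdot\f).
\]
These quantities increase with $I$. Codimension is subadditive for intersections of cones, so $\B_I(W+W')\leq\B_I(W)+\B_I(W')$. Also $\B(b\cdot\f^I)\geq\B_I(b\cdot\f)$, since $\partial_i\f^I=\partial_i\f$ for $i\in I$. It is therefore enough to bound $\B_I$ from below.

\begin{lemma}\label{sample}
Let $W\subseteq\Q^r$ be a subspace of dimension $v$. Let $I\subseteq[n]$ be a random set such that the events $i\in I$ are independent and have probability at least $\theta$. The probability that some $b\in W$ satisfies both $\B(b\cdot\f)\geq B$ and $\B_I(b\cdot\f)\leq k$ is at most
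\[
(3d)^{k+v}\,e^{-2\theta(B-k)/3}.
\]
\end{lemma}

\begin{proof}
In the affine space $(W\otimes\C)\times\C^n$, let $V_i$ be the set of $(b,\x)$ with $\partial_i(b\cdot\f)(\x)=0$. It is either the whole space or a hypersurface of degree at most $d$. We maintain a finite list of pairs $(Z,t)$, with $Z$ an irreducible subvariety and $t\geq0$ an integer. Initially the list consists of the whole space with $t=0$. For $i=1,\dots,n$, each pair is updated as follows.
\begin{itemize}
\item If $Z\subseteq V_i$, the pair is kept.
\item If $Z\not\subseteq V_i$ and $i\in I$, it is replaced by the pairs $(Z',t)$, where $Z'$ runs over the components of $Z\cap V_i$.
\item If $Z\not\subseteq V_i$ and $i\notin I$, it is replaced by $(Z,t+1)$.
\end{itemize}
Give $(Z,t)$ the weight $\deg Z\cdot(3d)^{-\codim Z}e^{2\theta t/3}$. By B\'ezout's theorem, the pairs produced by the second operation have total weight at most a third of the old one. The third operation multiplies the weight by $e^{2\theta/3}$. Since $(1-\theta/3)e^{-2\theta/3}\geq1-\theta$, we have
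\[
\theta/3+(1-\theta)e^{2\theta/3}\leq1.
\]
So the expected total weight never increases, and at the end it is at most $1$.

Suppose that $b$ is as in the statement. Let $Y$ be a component of codimension at most $k$ of the cone defined by $\partial_i(b\cdot\f)=0$, $i\in I$. The irreducible variety $\{b\}\times Y$ lies in $V_i$ for every $i\in I$. Hence we can follow through the process a sequence of pairs whose varieties all contain it. At least $B-k$ of the partial derivatives of $b\cdot\f$ do not vanish identically on $Y$, because together they cut $Y$ down to a subset of the singular locus. Each of the corresponding indices lies outside $I$ and increases $t$ along our sequence. The final pair thus has weight at least $(3d)^{-k-v}e^{2\theta(B-k)/3}$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decomp}]
We use the inequality $\ell/3-2/9\geq\ell/5$, which holds because $\ell\geq\log6$.

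(a) Assign each index independently and uniformly to one of the three blocks. Apply Lemma \ref{sample} with $W=\Q^r$, $\theta=1/3$, $B=6\ell Kr$ and $k=Kr$. The probability that a given block fails is at most
\[
\exp\Big(\ell(K+1)r-\tfrac29(6\ell-1)Kr\Big)\leq e^{-\ell r(K/5-1)}<\tfrac13 .
\]

(b) Give each index an independent uniform label in $[3]\times[L]$, and let $I_a$ be the set of indices whose label has first entry $a$. Fix $a$, and let $J_j$ be the set of indices with one of the labels $(a,1),\dots,(a,j)$. Starting from $W_0=\Q^r$, let $W_j$ be a subspace $W\subseteq W_{j-1}$ that maximizes
\[
KL\dim W-\B_{J_j}(W),
\]
chosen as a function of $J_1,\dots,J_j$. Comparison with $W=0$ gives $\B_{J_j}(W_j)\leq KL\dim W_j$.

Let $v=\dim W_{j-1}$, and suppose that $\dim W_j>v/2$. Then $v\geq1$, and $W_j$ contains a vector $b$ with
\[
\B(b\cdot\f)\geq6\ell L^2Kv,\qquad\B_{J_j}(b\cdot\f)\leq KLv.
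\]
Conditionally on $J_1,\dots,J_{j-1}$, Lemma \ref{sample} applies to $W_{j-1}$ and $J_j$ with $\theta=1/(3L)$. It bounds the probability of this event by
\[
\exp\Big(\ell(KL+1)v-\tfrac29(6\ell L-1)Kv\Big)\leq e^{-\ell(KL/5-1)}<\frac1{3L}.
\]
So there is a labelling for which $\dim W_j\leq\frac12\dim W_{j-1}$ for all $j$ and all three $a$. In particular $W_L=0$.

Now let $W$ be any subspace of dimension $m$. For some $j$, the space $U=W\cap W_{j-1}$ satisfies
\[
\dim(U+W_j)-\dim W_j=\dim(W\cap W_{j-1})-\dim(W\cap W_j)\geq m/L.
\]
Subadditivity and the choice of $W_j$ then give
\[
\B_{I_a}(W)\geq\B_{J_j}(U)\geq\B_{J_j}(U+W_j)-\B_{J_j}(W_j)\geq Km.\qedhere
\]
\end{proof}

\section{The minor arcs}

From now on $\p$ satisfies the hypothesis of Theorem \ref{T1} or that of Theorem \ref{T2}.

\begin{prop}\label{large}
Let $S$ be as in \eqref{S}, with $|w_i|\leq1$. For $0<\eps\leq1$,
\[
\big|\{\alpha\in\T^r:|S(\alpha)|\geq\eps\}\big|\lesssim\eps^{-11/12}N^{-D}(\log N)^n .
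\]
\end{prop}

For $I\subseteq[n]$ write $\f^I=\f_I+\g_I$, where $\f_I$ consists of the monomials in the variables $x_i$, $i\in I$, alone. Thus $\g_I$ consists of the monomials that involve both $I$ and its complement.

\begin{lemma}\label{mixed}
If $|S(\alpha)|\geq\eps$, then $\nu(\alpha\cdot\g_I)\gtrsim\eps^{2^{d+1}}(\log N)^{-n}$ for every $I$.
\end{lemma}

\begin{proof}
Write $\x=(\y,\z)$ according to $I$ and its complement. Two applications of the Cauchy--Schwarz inequality remove the weights and give
\[
\eps^4\leq\E_{\y,\y',\z,\z'}\,e\big(\alpha\cdot(\p(\y,\z)-\p(\y',\z)-\p(\y,\z')+\p(\y',\z'))\big).
\]
For fixed $\y',\z'$, the degree $d$ part of the phase is $\alpha\cdot\g_I(\y,\z)$. Now use \eqref{W1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
In the case of Theorem \ref{T1}, apply Proposition \ref{decomp}(a) with $K=48d^22^d$. In the case of Theorem \ref{T2}, apply Proposition \ref{decomp}(b) with $K=120d^22^dL^2$. In either case Proposition \ref{count} holds for each of $\f^{I_1},\f^{I_2},\f^{I_3}$ with the bound
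\begin{equation}\label{Ebound}
|E|\lesssim\kappa^{-1/(24\cdot2^d)}N^{-D}.
\end{equation}

Let $\Delta=\{|S|\geq\eps\}$ and $M=\lceil2\eps^{-2/3}\rceil$. For a block $I$, call $\alpha$ and $\alpha'$ \emph{$I$-close} if
\[
\nu((\alpha-\alpha')\cdot\f_I)\geq c\,\eps^{2^d}(\log N)^{-n}.
\]
By \eqref{W1} we can fix $0<c<1$ so that, whenever $\alpha$ and $\alpha'$ are not $I$-close,
\begin{equation}\label{orth}
|\E\,e(P)|\leq M^{-3}
\end{equation}
for every real polynomial $P$ of degree at most $d$ in the variables of $I$ with degree $d$ part $(\alpha-\alpha')\cdot\f_I$. The proposition follows from two claims.

\medskip
\noindent\textbf{Claim 1.} \emph{For each $\alpha$ and each block $I$, the set $E$ of points of $\Delta$ that are $I$-close to $\alpha$ has measure $O(\eps^{-1/4}N^{-D}(\log N)^n)$.}

\medskip
\noindent\textbf{Claim 2.} \emph{Among any $2M$ points of $\Delta$, two are $I$-close for some block $I$.}

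\medskip
Indeed, by Claim 2 a maximal subset of $\Delta$ containing no close pair has fewer than $2M$ elements. So $\Delta$ is covered by at most $6M$ sets of the kind in Claim 1.

To prove Claim 1, note that for $\alpha',\alpha''\in E$
\[
(\alpha'-\alpha'')\cdot\f^I=(\alpha'-\alpha)\cdot\f_I-(\alpha''-\alpha)\cdot\f_I+\alpha'\cdot\g_I-\alpha''\cdot\g_I .
\]
By \eqref{sub} and Lemma \ref{mixed}, the value of $\nu$ at this form is $\gtrsim\eps^{6\cdot2^d}(\log N)^{-4n}$. Now apply \eqref{Ebound}.

For Claim 2 we use the Hal\'asz--Montgomery form of Bessel's inequality. If $R$ vectors $v_i$ have squared norms at most $a$ and mutual inner products at most $M^{-3}$ in size, then
\begin{equation}\label{bessel}
\sum_i|\langle w,v_i\rangle|^2\leq a+RM^{-3}
\end{equation}
for every $w$ of norm at most $1$. This holds because the right side bounds the norm of the Gram matrix.

Suppose that $\Omega\subseteq\Delta$ has $2M$ points and contains no close pair. Write $\x=(\uu,\y,\z)$ according to the three blocks, and let $w(\uu)$, $w(\y)$, $w(\z)$ be the corresponding products of weights. Set
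\[
S_2(\alpha;\uu,\y)=\E_\z\,w(\z)\,e(\alpha\cdot\p(\uu,\y,\z)),\qquad S_1(\alpha;\uu)=\E_\y\,w(\y)\,S_2(\alpha;\uu,\y).
\]
For each $\alpha\in\Omega$ choose $(\uu_\alpha,\y_\alpha)$ maximizing $|S_2(\alpha;\uu,\y)|$. By \eqref{orth}, we may apply \eqref{bessel} to the functions $\z\mapsto e(\alpha\cdot\p(\uu_\alpha,\y_\alpha,\z))$. This gives
\[
\sum_{\alpha\in\Omega}\max_{\uu,\y}|S_2(\alpha;\uu,\y)|^2\leq2.
\]
Hence there is a set $\Omega'\subseteq\Omega$ of $M$ points for which $|S_2|^2\leq2/M$ everywhere.

Next fix $\uu$, and consider the functions $\y\mapsto S_2(\alpha;\uu,\y)$ with $\alpha\in\Omega'$. The inner product of two of them is an average over $\z,\z'$, with weights bounded by $1$, of the sums
\[
\E_\y\,e\big(\alpha\cdot\p(\uu,\y,\z)-\alpha'\cdot\p(\uu,\y,\z')\big).
\]
By \eqref{orth} it is at most $M^{-3}$ in size. So \eqref{bessel} gives $\sum_{\alpha\in\Omega'}|S_1(\alpha;\uu)|^2\leq3/M$ for every $\uu$.

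In the same way, the functions $\uu\mapsto S_1(\alpha;\uu)$ have mutual inner products at most $M^{-3}$ in size. Since $S(\alpha)=\E_\uu w(\uu)S_1(\alpha;\uu)$, there are unimodular numbers $\zeta_\alpha$ with
\[
(M\eps)^2\leq\E_\uu\Big|\sum_{\alpha\in\Omega'}\zeta_\alpha S_1(\alpha;\uu)\Big|^2\leq\frac3M+M^2\cdot M^{-3}=\frac4M .
\]
This contradicts $M^3\eps^2\geq8$, and Claim 2 follows.
\end{proof}

Now let $S_\Lambda$ be the sum \eqref{S} with every $w_i$ equal to $\Lambda$. Apply Proposition \ref{large} with $w_i=\Lambda/\log N$ and integrate over $\eps$. Since $19/20>11/12$, we obtain
\begin{equation}\label{moment}
\int_{\T^r}|S_\Lambda(\alpha)|^{19/20}\,d\alpha\lesssim N^{-D}(\log N)^{2n}.
\end{equation}

For $Q\leq N^{1/2}$, let $\mathfrak M(Q)$ be the union of the disjoint boxes
\[
\{a/q+N^{-d}\tau:\ |\tau|\leq Q\},\qquad q\leq Q,\quad a\in(\Z/q\Z)^r,\quad\gcd(a_1,\dots,a_r,q)=1,
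\]
and let $\mathfrak m(Q)$ be its complement in $\T^r$. The next lemma follows the argument of \cite[Section 5]{CM}.

\begin{lemma}\label{point}
For each $A>0$ there is a $C>0$ such that $|S_\Lambda|\leq(\log N)^{-A}$ on $\mathfrak m((\log N)^C)$. For each $0<\sigma\leq1/2$ there is a $\delta>0$ such that $|S_\Lambda|\leq N^{-\delta}$ on $\mathfrak m(N^\sigma)$.
\end{lemma}

\begin{proof}
Suppose that $|S_\Lambda(\alpha)|>1/P$, where $P=(\log N)^A$, or $P=N^\delta$ with $\delta$ small. Let $Q_0$ stand for $(\log N)^{O_A(1)}$ in the first case and for $N^{O(\delta)}$ in the second. The forms $\f_i$ are linearly independent, so there are $r$ monomials whose coefficient vectors $v_1,\dots,v_r\in\Z^r$ in $\f$ are independent. It suffices to show that each $\vartheta=\alpha\cdot v_i$ satisfies
\begin{equation}\label{approx}
\|q\vartheta\|\leq Q_0N^{-d}\quad\text{for some }1\leq q\leq Q_0,
\end{equation}
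because solving for $\alpha$ then shows that $\alpha\in\mathfrak M(Q)$ with $Q\lesssim Q_0^r$.

Suppose first that the monomial is $x_j^d$. Fixing the other variables gives a polynomial $g(x)=\vartheta x^d+\cdots$ with $|\sum_{x\leq N}\Lambda(x)e(g(x))|\gtrsim N/P$. For $P=(\log N)^A$, the estimate of Vinogradov and Hua states that this implies \eqref{approx}; see \cite[Lemma 10.8]{Hua}, or apply \cite[Theorem 1.3]{MS} on dyadic intervals. For $P=N^\delta$ use Dirichlet's theorem together with Harman's bound \cite[Theorem 1]{Ha}. The latter says that if $|\vartheta-a/q|<q^{-2}$ and $\gcd(a,q)=1$, then the sum is
\[
\lesssim N^{1+o(1)}\big(q^{-1}+N^{-1/2}+qN^{-d}\big)^{4^{1-d}}.
\]

Otherwise the monomial $x_{j_1}\cdots x_{j_d}$ belongs to $\g_I$ for $I=\{j_1\}$. Put $F=\alpha\cdot\g_I$. Lemma \ref{mixed} gives $\nu(F)\geq\kappa$ with $\kappa=(P\log N)^{-O(1)}$. Apply \eqref{W2} with $T$ a large constant multiple of $1/\kappa$. By the pigeonhole principle we may fix all coordinates of $\h'$ other than $t_i=h_{ij_i}$, $1\leq i<d$, keeping $\gtrsim\kappa T^{d-1}$ points. With $\mathbf e_j$ the standard basis vectors, Lemma \ref{bohr} then gives $\gtrsim\kappa T^{d-1}$ solutions of
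\[
\|t_1\cdots t_{d-1}\widetilde F(\mathbf e_{j_1},\dots,\mathbf e_{j_d})\|\leq T^{d-1}N^{-d},\qquad|t_i|\leq T.
\]
Only $O(T^{d-2})$ of them have some $t_i=0$, so there is one with $t_1\cdots t_{d-1}\neq0$. As $\widetilde F(\mathbf e_{j_1},\dots,\mathbf e_{j_d})$ is $\vartheta$ times a positive integer at most $d!$, this proves \eqref{approx}.
\end{proof}

\section{The major arcs}

Define
\[
G_{a,q}=\phi(q)^{-n}\sum_{\x\in((\Z/q\Z)^\times)^n}e(a\cdot\p(\x)/q),\qquad\mathcal I(\tau)=\int_{[0,1]^n}e(\tau\cdot\f(\xi))\,d\xi,
\]
and
\[
\mathcal E(Q)=\frac1N+\frac1N\max_{q\leq Q}\ \max_{g\bmod q}\ \sup_{0\leq y\leq N}\Big|\sum_{x\leq y,\ x\equiv g\,(q)}\Lambda(x)-\mathbf 1_{\gcd(g,q)=1}\frac y{\phi(q)}\Big|.
\]
If $Q$ is at most a fixed power of $\log N$, the Siegel--Walfisz theorem gives $\mathcal E(Q)\lesssim(\log N)^{-A}$ for every $A$. If no Dirichlet $L$-function vanishes in $\operatorname{Re}z>\Theta$, the explicit formula gives $\mathcal E(Q)\lesssim N^{\Theta-1}(\log N)^2$ for $Q\leq N^{1/2}$.

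\begin{lemma}\label{major}
For $q\leq Q$ and $|\tau|\leq Q$,
\[
S_\Lambda(a/q+N^{-d}\tau)=G_{a,q}\,\mathcal I(\tau)+O(Q^{n+1}\mathcal E(Q)).
\]
\end{lemma}

\begin{proof}
Split $\x$ into its $q^n$ residue classes, on each of which $e(a\cdot\p(\x)/q)$ is constant. In each variable the function $e(N^{-d}\tau\cdot\p(\x))$ has total variation $O(Q)$ on $[0,N]$. Partial summation therefore lets us replace the sums by integrals, one variable at a time, with error $O(Q\mathcal E(Q))$ per class. Finally, $N^{-d}\tau\cdot\p(N\xi)=\tau\cdot\f(\xi)+O(Q/N)$.
\end{proof}

Let $\mathcal R$ be the set of triples $(q,a,\tau)$ with $q\geq1$, with $a\in(\Z/q\Z)^r$ primitive, and with $\tau\in\R^r$. Give it the product of counting measure and Lebesgue measure. The part $\mathcal R(Q)$ on which $\max(q,|\tau|)\leq Q$ has measure $O(Q^{2r+1})$. By orthogonality,
\[
\mathcal M_{\p,\s}(N)=N^n\int_{\T^r}S_\Lambda(\alpha)e(-\alpha\cdot\s)\,d\alpha.
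\]
Using Lemma \ref{major} on $\mathfrak M(Q)$ and \eqref{moment} on $\mathfrak m(Q)$, we obtain
\begin{multline}\label{pre}
N^{D-n}\mathcal M_{\p,\s}(N)=\int_{\mathcal R(Q)}G_{a,q}\,\mathcal I(\tau)\,e\big(-\s\cdot(a/q+N^{-d}\tau)\big)\\
+O\Big(Q^{n+2r+2}\mathcal E(Q)+(\log N)^{2n}\sup_{\mathfrak m(Q)}|S_\Lambda|^{1/20}\Big).
\end{multline}

\section{The singular series}

The usual pointwise bounds are too weak under our hypotheses to complete the integral in \eqref{pre}. However, $G_{a,q}\mathcal I(\tau)$ does not depend on $N$, so we may apply the results above with any value of $N$ that suits us. Moment bounds serve the same purpose in \cite{RM1,KY}.

\begin{lemma}\label{tail}
There is a $c>0$ such that, for all $Q\geq1$,
\[
\int_{\mathcal R\setminus\mathcal R(Q)}|G_{a,q}\,\mathcal I(\tau)|\lesssim Q^{-c}.
\]
\end{lemma}

\begin{proof}
Let $C$ be given by Lemma \ref{point} with $A=1$. Suppose that $H=\max(q,|\tau|)$ is large, and choose $N$ with $H/4\leq(\log N)^C\leq H/2$. The boxes making up $\mathfrak M(H)$ are disjoint, so $a/q+N^{-d}\tau$ lies in $\mathfrak m((\log N)^C)$. Lemmas \ref{point} and \ref{major} give
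\begin{equation}\label{decay}
|G_{a,q}\,\mathcal I(\tau)|\lesssim(\log N)^{-1}\lesssim H^{-1/C}.
\end{equation}

Next, given a large $H$, choose $N$ so that $(\log N)^{2n}$ is comparable to $H^{1/(40C)}$. Then $H$ is bounded by a fixed power of $\log N$, so Lemma \ref{major} and \eqref{moment} give
\[
\int_{\mathcal R(2H)}|G_{a,q}\,\mathcal I(\tau)|^{19/20}\lesssim1+N^D\int_{\T^r}|S_\Lambda|^{19/20}\lesssim H^{1/(40C)}.
\]
Together with \eqref{decay}, this bounds the integral of $|G_{a,q}\mathcal I(\tau)|$ over $\mathcal R(2H)\setminus\mathcal R(H)$ by $O(H^{-1/(40C)})$. Now sum over dyadic values of $H$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
By Lemma \ref{tail}, both $\sum_{q,a}|G_{a,q}|$ and $\int|\mathcal I|$ are finite. Hence $\mu_\infty(N,\s)$ and
\[
\mathfrak S(\s)=\sum_{q\geq1}\mathfrak A(q),\qquad\text{where }\ \mathfrak A(q)=\sum_{a\text{ primitive}}G_{a,q}\,e(-\s\cdot a/q),
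\]
converge absolutely and are uniformly bounded. The integral in \eqref{pre} equals $\mathfrak S(\s)\mu_\infty(N,\s)+O(Q^{-c})$.

The function $\mathfrak A$ is multiplicative by the Chinese remainder theorem, and orthogonality gives
\[
\sum_{j=0}^t\mathfrak A(p^j)=\frac{p^{tr}M(p^t)}{\phi(p^t)^n}.
\]
So the limits $\mu_p(\s)$ exist, and $\mathfrak S(\s)=\prod_p\mu_p(\s)$ with absolute convergence. A nonsingular solution in $p$-adic units gives $M(p^t)\gtrsim_{p,\s}p^{t(n-r)}$ by Hensel's lemma, and hence $\mu_p(\s)>0$. If this holds for every $p$, the product is positive.

Take $Q=(\log N)^C$ in \eqref{pre}, with $C$ large in terms of $A$. Lemma \ref{point} and the Siegel--Walfisz theorem then give \eqref{asy}. Given a zero-free half-plane, take instead $Q=N^\sigma$ with $\sigma=(1-\Theta)/(2n+4r+4)$. Each error term is then bounded by a negative power of $N$.
\end{proof}

\section{Further remarks}

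Proposition \ref{large} allows arbitrary bounded weights, so the argument is not special to the primes. For integer points take $w_i=1$, use Weyl's inequality for the monomials $x_j^d$ in Lemma \ref{point}, and sum over all residues in $G_{a,q}$. This gives the Hardy--Littlewood formula with a power saving under the hypothesis of either theorem. In particular, for systems of equal degree, the quadratic dependence on $r$ in the theorems of Schmidt, Dietmann and Schindler can be made linear.

The examples of Section 1 suggest that the right hypothesis is $\B^{(m)}(\f)\geq C(d)m$ for all $m$, which would contain both theorems. We have not proved that this suffices. Two of the four factors of $L$ in Theorem \ref{T2} come from the passage between scales in Proposition \ref{count}(b). The other two come from the $L$ rounds of sampling in Proposition \ref{decomp}(b).

Finally, our bounds remain exponential in $d$, whereas the examples only force a rank of order $dr$. The factor $2^d$ in $c_d$ enters only through Weyl's inequality \eqref{W1}, as it does in Birch's theorem.

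\end{document}
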